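\documentclass[11pt]{amsart}

\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}

\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cross}{cr}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\CBall}{\overline{\mathbb{B}}}
\newcommand{\Sphere}{\mathbb{S}}
\newcommand{\Shell}{\mathbb{A}}
\newcommand{\HM}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
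\newcommand{\F}{\mathcal{F}}
\newcommand{\bad}{\mathcal{B}}
\newcommand{\Ao}{A^{\circ}}
\newcommand{\mean}{\mathbf{H}}
\newcommand{\eps}{\varepsilon}

\title[Finiteness under a Willmore-type bound]
{Finiteness of diffeomorphism and isotopy types\\ under a critical Willmore-type bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the M\"obius invariant energy $\int |\Ao|^m$ of closed connected manifolds of dimension $m \ge 2$ immersed in $\R^n$, where $\Ao$ is the trace-free second fundamental form. We prove that a bound on this energy alone leaves only finitely many diffeomorphism types, regardless of the codimension, and only finitely many ambient isotopy classes of embedded hypersurfaces. This carries the finiteness theorems of Langer and Breuning to the critical exponent. It also shows that in codimension one isotopy finiteness needs no self-avoiding term. In particular, the tori in $\R^3$ below a given Willmore energy have finitely many knot types. Next, we show that the Willmore energy of a torus knotted like a hyperbolic knot is at least a constant times the volume of the knot complement, and that this linear order is optimal. The starting point is the minimal stopping distance argument from the theory of Menger-like curvatures.
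\end{abstract}

\maketitle

\section*{Introduction}

The Willmore energy of a smooth closed surface $\Sigma \subseteq \R^3$ with principal curvatures $\kappa_1,\kappa_2$ is
\[
  W(\Sigma) = \frac14 \int_\Sigma (\kappa_1+\kappa_2)^2 \, d\HM^2 \,.
\]
An embedded torus bounds a solid torus in $\R^3 \cup \{\infty\}$. If the core of that solid torus is the knot $K$, we say that the torus has \emph{type $K$}. We set
\[
  W(K) = \inf \{ W(\Sigma) : \Sigma \text{ is a torus of type } K \} \,.
\]
The classical lower bound for $W(K)$ comes from total absolute curvature. Langevin and Rosenberg~\cite{LR} proved a F\'ary--Milnor theorem for tori, and the theory developed by Kuiper and Meeks~\cite{KM} gives $W(K) \ge 4\pi b(K)$, where $b(K)$ is the bridge number. This bound has the same value $8\pi$ for all two-bridge knots. For the M\"obius energy of curves, Freedman, He and Wang~\cite{FHW} proved much more: only finitely many knot types occur below each energy level. Is the same true for $W$? There are two obstacles. The energy is scale invariant, so topology may hide at arbitrarily small scales. It is also local, so distant parts of the surface may come arbitrarily close at no cost.

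The question has a counterpart in every dimension. For an immersion $f : M \to \R^n$ of a closed connected $m$-manifold, with second fundamental form $A$ and trace-free part $\Ao$, we define
\[
  \E(f) = \int_M |A|^m \qquad \text{and} \qquad \W(f) = \int_M |\Ao|^m \,.
\]
Both energies are scale invariant and $\W$ is M\"obius invariant. For a surface of genus $g$ in $\R^3$ one has $\W = 2W + 8\pi(g-1)$. Chern and Lashof~\cite{CL} bounded the Betti numbers of $M$ by $\E(f)$, and Shiohama and Xu~\cite{SX} obtained such a bound in terms of $\W(f)$. For $m \ge 3$ the recent scalar curvature inequality of~\cite{OAI} bounds the simplicial volume of $M$ by $\E(f)$. These invariants do not determine $M$ up to finitely many possibilities. Finiteness of diffeomorphism types is known if the volume and $\int |A|^p$ are bounded for some $p > m$. This is due to Langer~\cite{Lan} for surfaces, to Corlette~\cite{Cor} for $p = \infty$ and to Breuning~\cite{Bre} in general. Their proofs use graph representations of uniform size, which do not exist for $p=m$. At the critical exponent, finiteness theorems have relied on additional structure, such as a Ricci bound~\cite{AC} or minimality~\cite{CKM}.

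Finiteness of \emph{isotopy} types was proved by Kolasi\'nski, Strzelecki and von der Mosel~\cite{KSvdM} for nonlocal energies of Menger and tangent-point type, with an exponent above the critical one and a bound on the diameter. These energies keep distinct sheets apart, and the proof depends on this. We refer to~\cite{KvdM,DV} for later work on the regularizing effect of such energies. To our knowledge it has been open whether a bound on $\W$ or $\E$ implies either kind of finiteness, and also whether $W(K)$ is unbounded on two-bridge knots.

In this paper we answer these questions.

\begin{introthm}
  \label{thm:finite}
  Let $m \ge 2$ and $E < \infty$.
  \begin{enumerate}[label=\textup{(\alph*)}]
  \item Up to diffeomorphism, only finitely many closed connected $m$-manifolds admit an immersion $f$ into some Euclidean space with $\W(f) \le E$.
  \item The closed connected embedded hypersurfaces of $\R^{m+1}$ with $\W \le E$ fall into finitely many smooth ambient isotopy classes.
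  \end{enumerate}
\end{introthm}

Since $\W \le \E$, the same holds for $\E$. Both parts fail for $\int |A|^p$ with $p<m$, and part~(b) fails in codimension two; see Examples~\ref{ex:sub} and~\ref{ex:codim}. For $m=2$ we obtain

\begin{introcor}
  Closed connected surfaces embedded in $\R^3$ with bounded genus and bounded Willmore energy fall into finitely many isotopy classes. In particular, for each $E$ there are only finitely many knots $K$ with $W(K) \le E$.
\end{introcor}

We do not give an effective bound on the number of classes. For hyperbolic knots, however, we prove an estimate of optimal order. Let $\cross(K)$ denote the crossing number.

\begin{introthm}
  \label{thm:volume}
  There are absolute constants $c, C > 0$ such that every hyperbolic knot $K$ satisfies
  \[
    c \Vol(\Sphere^3 \setminus K) \le W(K) \le C \cross(K) \,.
  \]
  For the two-bridge knot with Conway notation $(2,2,\ldots,2)$ of length $2k$, $k \ge 2$, all three quantities are comparable to $k$.
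\end{introthm}

Our method comes from Kolasi\'nski's proof of uniform Ahlfors regularity for sets of finite Menger-like energy~\cite[Section~3]{Kol}, which builds on the work of Strzelecki and von der Mosel~\cite{SvdM}. Each point is given a \emph{stopping distance}, below which the set is under control and linked with small normal spheres. At a point whose stopping distance is almost minimal, all neighbouring points are under control too. The energy estimate at that point therefore contains no a priori constants. We apply this idea to the individual \emph{sheets}
\[
  M(x,r) = \text{the component of } f^{-1}(\Ball(f(x),r)) \text{ containing } x \,.
\]

\begin{introthm}
  \label{thm:ahlfors}
  There are $\eps_1, c_0 > 0$, depending only on $m$ and $n$, with the following property. If the integral of $|A|^m$ over $f^{-1}(\Ball(f(x),100r))$ is at most $\eps_1$, then
  \[
    c_0 r^m \le |M(x,r)| \le (1+3^{-m})\, \omega_m r^m \,.
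  \]
\end{introthm}

The point is the upper bound, in which $\eps_1$ does not depend on the number of sheets or on the total energy. This independence makes the estimate in Theorem~\ref{thm:volume} linear. For $m=2$, decompositions into flat sheets go back to Simon~\cite{Sim}.

Theorem~\ref{thm:ahlfors} shows that, away from boundedly many points, every sheet is flat at all small scales. We smooth all sheets at once by a procedure which, in codimension one, preserves their order. Then we shorten the necks around the exceptional points, in the spirit of~\cite{AC}. The outcome is the following normal form. We write $f \sim g$ if $f$ and $g$ are joined by a smooth homotopy of immersions, which is required to consist of embeddings when $f$ is an embedding and $n = m+1$.

\begin{introthm}
  \label{thm:normal}
  There is $V = V(E,m,n)$ such that for every immersion $f : M \to \R^n$ with $\W(f) \le E$ there is an immersion $g \sim f$ with $|A_g| \le 1$ and volume at most $V$.
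\end{introthm}

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} contains the notation, area bounds and a description of limits of sheets with vanishing energy. In Section~\ref{sec:ahlfors} we prove Theorem~\ref{thm:ahlfors} and deduce flatness of the sheets. The smoothing is constructed in Section~\ref{sec:smooth}. In Section~\ref{sec:necks} we shorten the necks and prove Theorem~\ref{thm:normal}. Theorem~\ref{thm:finite} is proved in Section~\ref{sec:finite} and Theorem~\ref{thm:volume} in Section~\ref{sec:volume}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Notation}
Throughout, $2 \le m < n$, the manifold $M$ is smooth, closed, connected and $m$-dimensional, and $f : M \to \R^n$ is a smooth immersion. The mean curvature vector $\mean$ is the trace of $A$. We write $|U|$ for the induced volume of $U \subseteq M$, and for $B \subseteq \R^n$ we set
\[
  \mu_f(B) = |f^{-1}(B)| \,, \qquad \E(f,B) = \int_{f^{-1}(B)} |A|^m \,.
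\]
Balls $\Ball(y,r)$ are open, and $\omega_m$ is the volume of the unit ball of $\R^m$. A \emph{plane} is an affine $m$-plane. The orthogonal projection onto the normal space of a plane $L$ is $\pi_L^\perp$. The tangential and normal parts of the position vector are $f^\top$ and $f^\perp$.

\begin{rem}
  Unless other arguments are displayed, $C$ and $c$ denote positive constants which depend only on $m$ and $n$ and may change from line to line.
\end{rem}

\subsection{Energy and area}

The next lemma combines the Morse theoretic argument of~\cite{SX} with the conformal volume idea of Li and Yau~\cite{LY}.

\begin{lem}
  \label{lem:area}
  There is $C = C(m)$ such that for all $y \in \R^n$ and $s>0$
  \[
    \E(f) \le C(1+\W(f)) \qquad \text{and} \qquad \mu_f(\Ball(y,s)) \le C(1+\W(f))\, s^m \,.
  \]
\end{lem}

\begin{proof}
  Let $v$ be a standard Gaussian vector in $\R^n$. Almost surely $\langle f, v\rangle$ is a Morse function. Let $N_k$ be its number of critical points of index $k$. Since $M$ is connected, $N_0 \le N_1 + 1$. The area formula on the normal bundle gives
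  \[
    \mathbb{E} N_k = (2\pi)^{-m/2} \int_M \mathbb{E} \big[\, |\det A_\nu| \, \mathbf{1}_{\{\operatorname{ind} A_\nu = k\}} \big] \,,
  \]
  where $\nu$ is a standard Gaussian normal vector and $A_\nu = \langle A,\nu\rangle = hI + \Ao_\nu$, with $h = \langle \mean,\nu\rangle/m$. If $h > 2|\Ao_\nu|$, the index is $0$ and $\det A_\nu \ge (h/2)^m$. If the index is $1$, then $A_\nu$ is not definite, because $m \ge 2$. So in that case $|h| \le |\Ao_\nu|$ and $|\det A_\nu| \le (2|\Ao_\nu|)^m$. Now $\mathbb{E} h_+^m = c(m)|\mean|^m$ and $\mathbb{E}|\Ao_\nu|^m \le C(m)|\Ao|^m$. Hence $\int |\mean|^m \le C(m)(1+\W(f))$, which gives the first estimate.

  Next, compose $(f-y)/s$ with the inverse stereographic projection onto $\Sphere^n \subseteq \R^{n+1}$. The new immersion has the same energy $\W$ and satisfies $|\mean| \ge m$, so its volume is at most $C(m)(1+\W(f))$. This volume is at least $s^{-m}\mu_f(\Ball(y,s))$, because the projection expands the unit ball.
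\end{proof}

We also use a standard consequence of the Michael--Simon inequality~\cite{MS}; cf.~\cite[8.3]{All}.

\begin{lem}
  \label{lem:lower}
  There are $\eps_0, c_0 > 0$ such that always $\E(f) > \eps_0$, and $|M(x,r)| \ge c_0 r^m$ whenever $\int_{M(x,r)} |A|^m \le \eps_0$.
\end{lem}

\subsection{Sheets with vanishing energy}

Let $f_i : M_i \to \R^n$ be immersions and let $U_i \subseteq M_i$. We say that $U_i$ \emph{converge in an open set $\Omega$ to a sum of planes} $L_j$ if the measures $B \mapsto |U_i \cap f_i^{-1}(B)|$ converge weakly in $\Omega$ to the locally finite sum $\sum_j \HM^m|_{L_j}$. A plane may be repeated. The following fact is known from the theory of curvature varifolds~\cite{Hut}; we include a proof.

\begin{lem}
  \label{lem:planes}
  Let $\Omega \subseteq \R^n$ be open and convex and let $U_i$ be a component of $f_i^{-1}(\Omega)$. Assume that $\sup_i |U_i| < \infty$ and $\int_{U_i} |A|^m \to 0$. Then a subsequence converges in $\Omega$ to a sum of planes. Along it, every limit in $\Omega$ of points of $f_i(U_i)$ lies on one of these planes.
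\end{lem}

\begin{proof}
  We have $\int_{U_i} |A| \to 0$. By Allard's compactness theorem~\cite[6.4]{All}, a subsequence converges to an integral varifold $V$ in $\Omega$. Let $T$ denote the projection onto the tangent space. Apply the divergence theorem to the field $\varphi(f_i,T)\,Te$, where $e$ is a constant vector and $\varphi$ is $C^1$ with compact support over $\Omega$. In the limit we get $\int T\nabla_y \varphi(y,T) \, dV = 0$. Disintegrate $V$ with respect to $T$. Almost every conditional measure is then invariant under translations along $T$ inside the convex set $\Omega$. So $V$ is an integral of the varifolds $L \cap \Omega$ with respect to a measure $\nu$ on the space of planes.

  Let $R$ be the rectifiable set carrying $V$. For $\nu$-almost every $L$, almost every point of $L \cap \Omega$ lies in $R$ and has $L$ as its affine tangent plane. These subsets of $R$ are disjoint and have positive measure, so there are countably many of them. Thus $\nu$ is atomic, and its weights are the integer multiplicities of $V$. The last assertion follows from Lemma~\ref{lem:lower}.
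\end{proof}

\section{Uniform Ahlfors regularity -- the proof of Theorem~\ref{thm:ahlfors}}
\label{sec:ahlfors}

We first show that if all points near $x$ are under control at a given scale and the energy is small, then $x$ is under control at a slightly larger scale. Then we apply this at a point with almost minimal stopping distance.

\subsection{The stopping distance}

\begin{defin}
  Set $\kappa = 3^{-m}$. The \emph{stopping distance} of $x \in M$ is
  \[
    d(x) = \sup \{ r > 0 : |M(x,s)| \le (1+\kappa)\,\omega_m s^m \text{ for all } s \le r \} \in (0,\infty] \,.
  \]
\end{defin}

Since $M(x,r) = \bigcup_{s<r} M(x,s)$, the bound also holds for $s = d(x)$. By compactness of $M$ we have $\inf d > 0$, but this a priori bound depends on $f$.

\begin{lem}
  \label{lem:one}
  Let $U_i = M_i(x_i,1)$, where $f_i(x_i) \to a$, $d(x_i) \ge 1$ and $\int_{U_i}|A|^m \to 0$. After passing to a subsequence the following holds.
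  \begin{enumerate}[label=\textup{(\roman*)}]
  \item In $\Ball(a,0.9)$ the sheets $U_i$ converge to a single plane $L \ni a$, with multiplicity one.
  \item Let $\Omega \subseteq \Ball(a,0.9)$ be open and convex. If $z_i, z_i' \in U_i$ and both $f_i(z_i)$ and $f_i(z_i')$ converge to points of $\Omega$, then for large $i$ the points $z_i$ and $z_i'$ lie in the same component of $f_i^{-1}(\Omega)$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Apply Lemma~\ref{lem:planes} to $f_i - f_i(x_i)$ in the unit ball. The limit has area at most $(1+\kappa)\omega_m$, and one of its planes passes through the centre. A further plane at distance less than $0.9$ from the centre would add at least $0.19^{m/2}\omega_m > \kappa\omega_m$. This proves (i).

  If (ii) fails, then along a subsequence we have two different components of $f_i^{-1}(\Omega)$, both contained in $U_i$. By Lemma~\ref{lem:planes} each of them subconverges in $\Omega$ to a nonempty sum of planes. This contradicts (i).
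\end{proof}

\begin{lem}
  \label{lem:gain}
  There is $\eps_1 \in (0,\eps_0]$ with the following property. If $\E(f,\Ball(f(x),3)) \le \eps_1$ and $d(x') \ge 1$ for all $x' \in M(x,1)$, then $d(x) \ge 1.1$.
\end{lem}

\begin{proof}
  Suppose that $(f_i,x_i)$ are counterexamples with energies tending to zero and $f_i(x_i)=0$. We pass to subsequences freely. Let $L$ be the limit plane of $U_i = M_i(x_i,1)$. Choose finitely many $a_j \in L$ with $|a_j| = 0.5$ such that the balls $\Ball(a_j,0.8)$ cover $L \cap \CBall(0,1.2)$. Choose $x_{ij} \in U_i$ with $f_i(x_{ij}) \to a_j$, and set $U_{ij} = M_i(x_{ij},1)$ and $\Omega_j = \Ball(a_j,0.9)$.

  Lemma~\ref{lem:one} applies to each sequence $(U_{ij})_i$. By part (ii) for $U_i$, the points $x_i$ and $x_{ij}$ lie in one component of $f_i^{-1}(\Omega_j \cap \Ball(0,0.9))$. This component is contained in both $U_i$ and $U_{ij}$, and its limit is nonempty. So $x_i \in U_{ij}$, and the limit plane of $U_{ij}$ is $L$.

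  We claim that for large $i$
  \begin{equation}
    \label{eq:cover}
    M_i(x_i,1.2) \subseteq N_i = \bigcup_j \big( U_{ij} \cap f_i^{-1}(\Ball(a_j,0.8)) \big) \,.
  \end{equation}
  The set $N_i$ is open and contains $x_i$. So if \eqref{eq:cover} fails, there is $z_i \in \overline{N_i} \setminus N_i$ with $|f_i(z_i)| < 1.2$. We may assume that $z_i \in U_{ij}$ for a fixed $j$ and that $f_i(z_i) \to b \in L \cap \CBall(a_j,0.8)$. Pick $k$ with $b \in \Ball(a_k,0.8)$. The convex set $\Omega_j \cap \Omega_k$ contains $0$ and $b$. By part (ii) for $U_{ij}$, the points $x_i$ and $z_i$ lie in one component of its preimage. Since $x_i \in U_{ik}$, this component lies in $U_{ik}$. Hence $z_i \in N_i$ for large $i$, a contradiction.

  By \eqref{eq:cover} and Lemma~\ref{lem:planes}, the sheets $M_i(x_i,1.2)$ converge in $\Ball(0,1.2)$ to a multiple of $L$. For large $i$, their points over $\CBall(0,0.1)$ belong to $U_i$. This follows from \eqref{eq:cover} and part (ii) for $U_{ij}$, with $\Omega = \Omega_j \cap \Ball(0,0.9)$. So the multiplicity is one. Therefore $|M_i(x_i,s)| \le (1+o(1))\,\omega_m s^m$ uniformly in $s \in [1,1.1]$, and $d(x_i) \ge 1.1$ for large $i$. This is a contradiction.
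\end{proof}

\subsection{The proof of Theorem~\ref{thm:ahlfors}}

For $\eps \in (0,\eps_1]$ and $y \in \R^n$ we set
\[
  \rho(y) = \rho_\eps(y) = \sup \{ r > 0 : \E(f,\Ball(y,r)) \le \eps \} \,.
\]
This function is positive, finite and $1$-Lipschitz, and
\begin{equation}
  \label{eq:rho}
  \E(f,\Ball(y,\rho(y))) \le \eps \le \E(f,\CBall(y,\rho(y))) \,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:ahlfors}]
  The lower bound is Lemma~\ref{lem:lower}. For the upper bound it suffices to show that
  \[
    \lambda = \inf_{x \in M} \frac{d(x)}{\rho(f(x))} \ge \frac{1}{100} \,.
  \]
  We know that $\lambda > 0$. Assume that $\lambda < 1/100$ and choose $x$ with $d(x) < 1.05\,\lambda\rho(f(x))$. Rescale so that $0.98\,\lambda\rho(f(x)) = 1$. Then $\rho(f(x)) > 100$. Every $x' \in M(x,1)$ satisfies $\rho(f(x')) \ge 0.99\,\rho(f(x))$, and hence $d(x') \ge 1$. Lemma~\ref{lem:gain} gives $d(x) \ge 1.1$, whereas $d(x) < 1.05/0.98 < 1.1$.
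\end{proof}

\subsection{Flatness and linking}

We use the notation
\[
  R_x = \tfrac{1}{1000}\,\rho(f(x)) \qquad \text{and} \qquad S_x = f(M(x,R_x)) \,.
\]

\begin{cor}
  \label{cor:flat}
  For every $\sigma > 0$ there is $\eps = \eps(\sigma,m,n) \in (0,\eps_1]$ such that the following holds for all $f$ and $x$.
  \begin{enumerate}[label=\textup{(\roman*)}]
  \item The map $f$ embeds $M(x,R_x)$. If $x' \in M(x,R_x/2)$ and $s \le R_x/10$, then
    \[
      S_x \cap \Ball(f(x'),s) = f(M(x',4s)) \cap \Ball(f(x'),s) \,.
    \]
    In particular $\dist(\cdot,S_x) = \dist(\cdot,S_{x'})$ on $\Ball(f(x'),R_x/25)$.
  \item For $a \in S_x \cap \Ball(f(x),R_x/10)$ and $s \le R_x/20$ there is a plane $L \ni a$ with
    \[
      |\dist(\cdot,S_x) - \dist(\cdot,L)| \le \sigma s \quad \text{on } \Ball(a,s) \,.
    \]
  \item If $n=m+1$, then $S_x$ divides $\Ball(f(x),R_x)$ into two components. In the situation of \textup{(ii)}, the signed distance $u_x$ from $S_x$ differs on $\Ball(a,s)$ from a signed distance from $L$ by at most $3\sigma s$.
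  \end{enumerate}
\end{cor}

\begin{proof}
  We may assume that $\sigma$ is small. Let $z \in M$ and $r \le \rho(f(z))/100$, so that $r \le d(z)$. If $\eps$ is small enough, Lemma~\ref{lem:one} and an argument by contradiction give two facts. First, for some plane $L \ni f(z)$,
  \begin{equation}
    \label{eq:flat}
    |\dist(\cdot,f(M(z,r))) - \dist(\cdot,L)| \le \sigma r/8 \quad \text{on } \Ball(f(z),r/3) \,.
  \end{equation}
  Second, $M(z,r) \cap f^{-1}(\Ball(f(z),r/4)) \subseteq M(z,r/2)$. Iterating the second fact we get
  \begin{equation}
    \label{eq:llc}
    M(z,r) \cap f^{-1}(\Ball(f(z),s)) \subseteq M(z,4s) \quad \text{for all } s>0 \,.
  \end{equation}

  For $x' \in M(x,R_x)$ we have $M(x,R_x) \subseteq M(x',2R_x)$ and $2R_x \le \rho(f(x'))/100$. Letting $s \to 0$ in \eqref{eq:llc}, with $z=x'$, shows that $f$ is injective on $M(x,R_x)$. Formula \eqref{eq:llc} also gives one inclusion in (i), and the other holds because $M(x',4s) \subseteq M(x,R_x)$. In (ii) we have $a = f(x')$ with $x' \in M(x,R_x/2)$, by (i). Now use (i) with $2s$ in place of $s$, and \eqref{eq:flat} with $r=8s$.

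  In (iii), $S_x$ is a connected properly embedded hypersurface of a ball, so its complement has two components. As in~\cite{Kol}, we carry a linked normal sphere, here a pair of points, from the smallest scales upwards. Let $L_s$ be the plane from (ii). The set $\{ y \in \Ball(a,s) : \dist(y,L_s) > \sigma s \}$ consists of two convex caps disjoint from $S_x$. For very small $s$ they lie on different sides of $S_x$, because $S_x$ is smooth. The angle between $L_s$ and $L_{s/2}$ is at most $C\sigma$, so each cap at scale $s$ meets the corresponding cap at scale $s/2$. By induction the caps lie on different sides for every $s \le R_x/20$. Together with (ii) this gives the estimate.
\end{proof}

\section{Smoothing without crossing}
\label{sec:smooth}

The main result of this section turns the integral bound into a pointwise one.

\begin{prop}
  \label{prop:smooth}
  For every $\eta \in (0,1)$ and every $f$ there are an immersion $g \sim f$ and a finite set $P \subseteq \R^n \setminus g(M)$ such that
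  \[
    \# P \le C(\eta,m,n)(1+\W(f)) \,, \qquad |A_g| \le \frac{\eta}{\dist(g,P)}
  \]
  \[
    \text{and} \qquad \mu_g(\Ball(y,s)) \le C_{\mathrm{ar}}(1+\W(f))\, s^m \quad \text{for all } y \in \R^n,\ s>0 \,.
  \]
  The constant $C_{\mathrm{ar}} \ge 1$ depends only on $m$ and $n$.
\end{prop}

Smoothing a flat set at a given scale is a familiar device, see e.g.~\cite{Sem}. Here all sheets are smoothed at the same scale, which is a function on $\R^n$. For hypersurfaces we average the signed distance, and this operation is monotone. In higher codimension we use the ridge of the averaged squared distance, following Fefferman, Mitter and Narayanan~\cite{FMN}.

Fix a small $\sigma > 0$ and take $\eps$ from Corollary~\ref{cor:flat}. The constants $C$ and $c$ below do not depend on $\sigma$. By Whitney's regularization there is a smooth function $r : \R^n \to (0,\infty)$ with
\[
  c\rho \le r \le 10^{-6}\rho \,, \qquad |\nabla r| \le \tfrac14 \,, \qquad |\nabla^2 r| \le C/r \,.
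\]
On the ball $B_x = \Ball(f(x),R_x/100)$ we have $r \le R_x/900$. Let $\phi$ be a smooth radial probability density supported in the unit ball of $\R^n$.

\subsection{The defining equations}

If $n = m+1$ we set
\[
  G_x(y,s) = \int \phi(z)\, u_x(y+sz)\, dz \,.
\]
If $n > m+1$ we set
\[
  D_x(y,s) = \frac12 \int \phi(z) \dist(y+sz,S_x)^2 \, dz \qquad \text{and} \qquad G_x = \Pi\, \nabla_y D_x \,,
\]
where $\Pi$ is the spectral projection of $\nabla_y^2 D_x$ belonging to the eigenvalues larger than $\frac12$. In both cases we define, for $t \in (0,1]$,
\[
  Z_{x,t} = \{ y \in B_x : \dist(y,S_x) < t\,r(y) ,\ G_x(y,t\,r(y)) = 0 \} \,, \qquad Z_{x,0} = S_x \cap B_x \,.
\]

\begin{lem}
  \label{lem:family}
  If $\sigma$ is small, the sets $Z_{x,t}$, $t \in [0,1]$, form a smooth family of $m$-dimensional submanifolds whose trace is closed in $B_x \times [0,1]$. The normal velocity of the family is at most $C\sigma r$. Moreover $|A| \le C\sigma/r$ on $Z_{x,1}$, and for $y_0 \in Z_{x,1}$ the set $Z_{x,1} \cap \Ball(y_0,2r(y_0))$ is contained in a $1$-Lipschitz graph over a plane.
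\end{lem}

\begin{proof}
  Let $y_0 \in B_x$, $t \in (0,1]$ and $s_0 = t\,r(y_0) > \dist(y_0,S_x)$. Let $a \in S_x$ be a point nearest to $y_0$, and let $L$ be the plane given by Corollary~\ref{cor:flat} for $\Ball(a,5s_0)$. If $S_x$ is replaced by $L$, then $D_x$ becomes $\frac12\dist(y,L)^2 + cs^2$ and $G_x$ becomes $\pi_L^\perp(y-a)$. For $n=m+1$ we identify the normal line with $\R$. We differentiate the convolutions up to four times, putting the derivatives on the kernel. This shows that $\Pi$ is smooth and $C\sigma$-close to $\pi_L^\perp$, and that
  \begin{equation}
    \label{eq:model}
    \big| \nabla^k_{y,s} \big( G_x(y,s) - \pi_L^\perp(y-a) \big) \big| \le C\sigma s_0^{1-k} \quad \text{for } k = 0,1,2 \,,
  \end{equation}
  whenever $|y-y_0| \le 2s_0$ and $s_0/2 \le s \le 2s_0$.

  The map $\pi_L^\perp$ is injective on the image of $\Pi$, so $G_x = 0$ is equivalent to $\pi_L^\perp G_x = 0$. Substitute $s = t\,r(y)$ and note that $|\nabla_y s| \le \frac14$, $|\nabla_y^2 s| \le C/s$ and $\partial_t s = r$. For $t>0$, the smoothness, the two bounds and the graph property now follow from \eqref{eq:model} and the implicit function theorem. We also get $\dist(y,S_x) \le C\sigma t\,r(y)$ on $Z_{x,t}$, which gives closedness.

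  Near $S_x$ the functions $u_x$ and $\dist(\cdot,S_x)^2$ are smooth. So $G_x$ extends smoothly across $s=0$ as an even function of $s$. At $s=0$ it equals $u_x$, or $y$ minus its nearest point in $S_x$. By the implicit function theorem, for small $|t|$ the zero set of $G_x(y,t\,r(y))$ near $S_x$ is a smooth family at distance $O(t^2)$ from $S_x$. It therefore coincides with $Z_{x,t}$ for small $t \ge 0$.
\end{proof}

Let $f_t(x)$ be the trajectory of the normal velocity of $Z_{x,t}$ which starts at $f(x)$. By Lemma~\ref{lem:family} it exists for all $t \in [0,1]$ and
\begin{equation}
  \label{eq:move}
  |f_t(x) - f(x)| \le C\sigma t\, r(f(x)) \,.
\end{equation}
Let $x' \in M(x,R_x/200)$. By Corollary~\ref{cor:flat}(i), the maps $G_x$ and $G_{x'}$ agree up to sign near the trajectory of $x'$. So on $M(x,R_x/200)$ the map $f_t$ is the composition of $f$ with the flow of the single family $Z_{x,t}$. Hence $(f_t)$ is a smooth homotopy of immersions, and
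\begin{equation}
  \label{eq:inj}
  f_t \text{ maps } M(x,R_x/200) \text{ injectively into } Z_{x,t} \,.
\end{equation}

\subsection{Preservation of the order}

\begin{lem}
  \label{lem:embedded}
  If $n=m+1$ and $f$ is an embedding, then every $f_t$ is an embedding.
\end{lem}

\begin{proof}
  Suppose that $f_t(x) = f_t(x') = y$, where $x \ne x'$ and $t>0$. Put $s = t\,r(y)$ and $B = \Ball(y,5s)$. By \eqref{eq:move}, $f(x)$ and $f(x')$ are within $C\sigma s$ of $y$. By Corollary~\ref{cor:flat}(i), $S_{x'} \cap B$ is contained in the connected set $f(U')$, where $U' = M(x',R_{x'}/10)$.

  This set is disjoint from $S_x$. Otherwise $U'$ would meet $M(x,R_x)$, since $f$ is injective, and so $U' \subseteq M(x,R_x)$. Corollary~\ref{cor:flat}(i) would then give $x' \in M(x,R_x/200)$, contrary to \eqref{eq:inj}. The same argument applies with $x$ and $x'$ exchanged. So we may choose the signs in such a way that
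  \[
    u_x > 0 \text{ on } S_{x'} \cap B \qquad \text{and} \qquad u_{x'} < 0 \text{ on } S_x \cap B \,.
  \]
  The set $B \cap \{u_x \le 0\} \cap \{u_{x'} \ge 0\}$ is closed in $B$. It misses $S_x$ and $S_{x'}$, so it is also open and is not all of $B$. Hence it is empty.

  We claim that $u_x > u_{x'}$ on $\Ball(y,s)$. Let $w \in \Ball(y,s)$ and $u_{x'}(w) \ge 0$, so that $u_x(w) > 0$. A shortest segment from $w$ to $S_x$ lies in $B$ and ends at a point where $u_{x'} < 0$. It meets $S_{x'}$ before its end, so $u_x(w) > u_{x'}(w)$. The case $u_x(w) \le 0$ is symmetric, and in the remaining case $u_x(w) > 0 > u_{x'}(w)$.

  Averaging gives $G_x(y,s) > G_{x'}(y,s)$. This is impossible, since both numbers are zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
  Set $g = f_1$. Then $g \sim f$ and $|A_g| \le C\sigma/\rho(g)$.

  We choose points $p_1, p_2, \ldots$ in turn. Consider all $p$ for which $\CBall(p,\rho(p))$ misses the balls of this form chosen before. Take for $p_j$ one of them with $\rho(p_j)$ at most twice the infimum of $\rho(p)$. By \eqref{eq:rho} the process stops after at most $\E(f)/\eps$ steps. For any $y$, the first chosen ball meeting $\CBall(y,\rho(y))$ has radius at most $2\rho(y)$, so $\dist(y,\{p_j\}) \le 3\rho(y)$. Since $\inf \rho > 0$, a small perturbation of the points $p_j$ gives a set $P$ disjoint from $g(M)$ with $\dist(\cdot,P) \le 4\rho$. Taking $\sigma = c\eta$ and using Lemma~\ref{lem:area} we obtain the first two estimates.

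  For the third, fix $y$ and put $r = r(y)$. Among the points $x$ with $g(x) \in \Ball(y,r/2)$, choose a maximal family $x_j$ with disjoint sheets $M(x_j,r/4)$. By \eqref{eq:move} and Lemma~\ref{lem:lower} it has at most $Cr^{-m}\mu_f(\Ball(y,2r))$ elements. The sheets $M(x_j,r)$ cover $g^{-1}(\Ball(y,r/2))$. So \eqref{eq:inj} and the graph property in Lemma~\ref{lem:family} give
  \[
    \mu_g(\Ball(y,s)) \le C (s/r)^m \mu_f(\Ball(y,2r)) \quad \text{for } s \le r/2 \,.
  \]
  If $s > r/2$, cover $\Ball(y,s)$ by balls $\Ball(y_j,r(y_j)/2)$ centred in it, such that the balls $\Ball(y_j,2r(y_j))$ have bounded overlap. Summation gives $\mu_g(\Ball(y,s)) \le C\mu_f(\Ball(y,7s))$. In both cases Lemma~\ref{lem:area} completes the proof.
\end{proof}

\section{Shortening the necks -- the proof of Theorem~\ref{thm:normal}}
\label{sec:necks}

We now remove the exceptional points one at a time. Fix $\Lambda_0 \ge 1$ and a number $\eta = \eta(\Lambda_0,m,n) \in (0,\frac1{10})$ so small that Lemma~\ref{lem:neck} below holds.

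\begin{defin}
  Let $k \ge 0$ and $\Lambda \ge 1$. We write $f \in \F(k,\Lambda)$ if $|M| \le \Lambda$ and there is a set $P \subseteq \R^n \setminus f(M)$ of at most $k$ points such that
  \begin{gather}
    \label{eq:F1}
    |A| \le \max\{ \Lambda, \eta/\dist(f,P) \} \,, \\
    \label{eq:F2}
    \mu_f(\Ball(p,s)) \le \Lambda_0 s^m \quad \text{for } p \in P ,\ s \le 1/\Lambda \,.
  \end{gather}
  For $P = \emptyset$ condition \eqref{eq:F1} means $|A| \le \Lambda$.
\end{defin}

\begin{prop}
  \label{prop:induct}
  For $k \ge 1$ there is $\Lambda' = \Lambda'(k,\Lambda,\Lambda_0,m,n)$ such that for every $f \in \F(k,\Lambda)$ there is $f' \in \F(k-1,\Lambda')$ with $f' \sim f$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
  Set $\Lambda_0 = C_{\mathrm{ar}}(1+E)$ and apply Proposition~\ref{prop:smooth} with the corresponding $\eta$. After rescaling to volume one we get an element of $\F(k,1)$ with $k = k(E,m,n)$. Applying Proposition~\ref{prop:induct} $k$ times we reach $\F(0,\Lambda)$ with $\Lambda = \Lambda(E,m,n)$. It remains to dilate by $\Lambda$.
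\end{proof}

\subsection{A single neck}

Let $\Shell(a,b) = \{ y \in \R^n : a \le \log|y| \le b \}$.

\begin{lem}
  \label{lem:neck}
  Let $b - a \ge 10$. Assume that $\mu_f(\Ball(0,e^t)) \le \Lambda_0 e^{mt}$ for $t \in [a,b+2]$ and that
  \[
    |A|\,|f| \le 2\eta \quad \text{and} \quad |f^\perp| \le 3\eta |f| \qquad \text{on } f^{-1}(\Shell(a-2,b+2)) \,.
  \]
  If $\eta$ is small in terms of $\Lambda_0$, $m$ and $n$, then there is $f' \sim f$ with the following properties. We have $f' = f$ where $\log|f| \ge b$, and $f' = e^{b-a-10} f$ where $\log|f| \le a$. The set $f^{-1}(\Shell(a,b))$ is mapped by $f'$ into $\Shell(b-10,b)$, with $|A_{f'}| \le Ce^{-b}$ and with volume at most $C\Lambda_0 e^{mb}$.
\end{lem}

\begin{proof}
  \emph{Step 1: coordinates.} Let $U$ be a component of $f^{-1}(\Shell(a-2,b+2))$. The function $\log|f|$ has no critical points on $U$, so $U \cap f^{-1}(\Shell(t-1,t+1))$ is connected for every $t \in [a,b]$. Intrinsic balls of radius $e^t/100$ centred in this set have volume at least $ce^{mt}$, by the curvature bound. At most $C\Lambda_0$ of them are disjoint. So any two points of the set are joined in $U$ by a path of length at most $C\Lambda_0 e^t$ on which $|f| \ge e^{t-2}$. Hence the tangent spaces on this set differ by at most $\eta' = C\Lambda_0\eta$, and we assume that $\eta'$ is small.

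  Choosing frames at unit steps and interpolating, we find a smooth path $R : [a,b] \to SO(n)$ such that $|R'| + |R''| \le C\eta'$ and $R(t)\R^m$ is $C\eta'$-close to these tangent spaces. Introduce coordinates $(t,\omega,h) \in [a,b] \times \Sphere^{m-1} \times (\R^m)^\perp$ by
  \[
    y = e^t R(t)\, \Theta(\omega,h) \,, \qquad \Theta(\omega,h) = \frac{\omega + h}{\sqrt{1+|h|^2}} \,.
  \]
  On $f(U)$ we have $|h| \le C\eta'$. The map $(t,\omega) \circ f$ is a local diffeomorphism, because up to errors $C\eta'$ in its differential it is the polar coordinate map of $R(t)\R^m$. It is proper, so it is a covering of $[a,b] \times \Sphere^{m-1}$. Thus the part of $U$ over $\Shell(a,b)$ can be identified with $[a,b] \times \Gamma$, where $\varpi : \Gamma \to \Sphere^{m-1}$ is a finite covering, and
  \[
    f(t,\gamma) = e^t R(t)\, \Theta(\varpi(\gamma), h(t,\gamma)) \,.
  \]
  The curvature bound gives $\|h\|_{C^2} \le C$. By the area bound, the degrees of the coverings for all components add up to at most $C\Lambda_0$.

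  Suppose that $f$ is an embedding and $n=m+1$. Then one path $R$ serves all components. Indeed, the fibres of $\varpi$ are ordered by the value of $h \in \R$, so $\varpi$ has degree one. The slice of $f(U)$ at level $t$ therefore separates the two caps $\{\pm h > C\eta'\}$ of the sphere of radius $e^t$. The slice of another component is connected and disjoint from it, and passes $C\eta'$-close to every point of its own equator. If the two equators formed an angle larger than a suitable multiple of $\eta'$, the second slice would meet both caps. This is impossible.

  \emph{Step 2: deformation.} Let $\tau : [a,b] \to [b-10,b]$ be an increasing diffeomorphism which is a translation on $[a,a+2]$ and the identity on $[b-2,b]$. The universal cover of $SO(n)$ is compact, since $n \ge 3$. So there is a path $\hat R : [b-10,b] \to SO(n)$ with $\|\hat R\|_{C^2} \le C$ such that $\hat R \circ \tau$ equals $R$ on $[a,a+2] \cup [b-2,b]$ and is homotopic to $R$ relative to this set. Let $\lambda : [a,b] \to (0,1]$ be smooth, with $\|\lambda\|_{C^2} \le C$, equal to $1$ on $[a,a+1] \cup [b-1,b]$ and equal to a constant $\lambda_0$ on $[a+2,b-2]$. Define
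  \[
    f'(t,\gamma) = e^{\tau(t)} \hat R(\tau(t))\, \Theta\big(\varpi(\gamma), \lambda(t) h(t,\gamma)\big) \,.
  \]
  We deform $(t,R,1)$ to $(\tau,\hat R \circ \tau,\lambda)$, linearly in the first and third entries, and dilate the inner part of $M$ accordingly. At each stage $t$ and $\omega$ can be recovered smoothly from the image point, so we have a homotopy of immersions. If all components share the path $R$, each stage is the composition of $f$ with an injective map. Hence $f' \sim f$.

  Choose $\lambda_0$, depending on $\tau$, so small that $\lambda h$ has $C^2$ norm at most $C$ in the coordinates $(\tau,\gamma)$. In these coordinates $e^{-b}f'$ has $C^2$ norm at most $C$. Its differential is bounded below, since $(\tau,\omega)$ is a $C$-Lipschitz function of the image point. This gives the bounds on curvature and volume.
\end{proof}

\subsection{Removing one exceptional point}

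\begin{proof}[Proof of Proposition~\ref{prop:induct}]
  We may assume that $0 \in P$. Set $t_0 = \min \log|f|$, $t_* = \log(\eta/\Lambda)$,
  \[
    \bad_0 = \{t_*\} \cup \{ \log|p| : p \in P \setminus \{0\} \} \qquad \text{and} \qquad J = \{ t \le t_* : \dist(t,\bad_0) \ge 1 \} \,.
  \]
  The set $J$ is a union of at most $k$ intervals. Where $\log|f| \in J$ we have $\dist(f,P) \ge |f|/2$, and hence $|A|\,|f| \le 2\eta$.

  \emph{Step 1: critical points.} The Hessian of $\frac12|f|^2$ is $I + \langle A,f\rangle$. So all critical points with $\log|f| \in J$ are nondegenerate minima. Let $I_0$ be an interval of $J$ with right end $b$. Consider the critical points with values of $\log|f|$ in $I_0 \cap (-\infty,b-1]$. By Morse theory they lie in distinct components of $\{\log|f| < b\}$, and each of these components contains a point with $|f| = \frac34 e^b$. The intrinsic ball of radius $e^b/8$ about that point has volume at least $ce^{mb}$. By \eqref{eq:F2} there are at most $C\Lambda_0$ such critical points.

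  Add their values to $\bad_0$, for every $I_0$. We obtain a set $\bad$ with $\#\bad \le Ck\Lambda_0$ such that every critical value of $\log|f|$ not exceeding $t_*$ lies within distance $2$ of $\bad$.

  \emph{Step 2: necks.} Let $K = 5 + \log(1/\eta)$. A \emph{neck} is a component $[a,b]$ of the set $\{ t \in [t_0,t_*] : \dist(t,\bad) \ge K \}$ of length at least $10$. We check the hypotheses of Lemma~\ref{lem:neck}. Only the bound on $f^\perp$ needs proof. For a tangent vector $v$ we have $\partial_v |f^\perp|^2 = -2\langle A(v,f^\top), f^\perp\rangle$. Along a gradient line of $|f|$, parametrized by $|f|$, the derivative of $|f^\perp|$ is therefore at most $|A|\,|f| \le 2\eta$. Start at $x$ with $\log|f(x)| \in [a-2,b+2]$ and follow this line down to the level $|f| = \eta|f(x)|$. By the choice of $K$ we stay in $J$ and meet no critical point. Hence $|f^\perp(x)| \le \eta|f(x)| + 2\eta|f(x)|$.

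  Apply Lemma~\ref{lem:neck} to all necks, starting with the outermost one, and call the result $f'$. The shells of the necks divide the rest of $\R^n$ into \emph{blocks}. Over each block $f' = \theta f$ with a constant $\theta \ge 1$, and $\theta = 1$ on the unbounded block. Every $p \in P \setminus \{0\}$ lies in a block together with the shell $\Shell(\log|p|-1,\log|p|+1)$. Let $P'$ consist of the corresponding points $p' = \theta p$. Then $\# P' \le k-1$ and $P' \cap f'(M) = \emptyset$.

  \emph{Step 3: the new constants.} All necks now have length $10$, so
  \[
    |f'| \ge \delta = \exp\big( t_* - (2K+20)\,\#\bad \big) \,.
  \]
  By \eqref{eq:F2} each bounded block contributes at most $C\Lambda_0$ to the new volume, and so does each neck. So the volume is at most $\Lambda + Ck\Lambda_0^2$.

  On the necks $|A_{f'}| \le C/\delta$. Let $f(x)$ lie in a block. If $\dist(f(x),P) \ge |f(x)|/2$, then \eqref{eq:F1} gives $|A_{f'}(x)| \le \max\{\Lambda, 2\eta/\delta\}$. Otherwise the point of $P$ nearest to $f(x)$ is nonzero and lies in the same block. Then \eqref{eq:F1} rescales to $|A_{f'}(x)| \le \max\{\Lambda, \eta/\dist(f'(x),P')\}$.

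  Finally, let $p' \in P'$ and $s \le \delta/4$. If $|p'| < \delta/2$, then $\Ball(p',s)$ misses $f'(M)$. Otherwise this ball lies in the dilated block of $p$, and \eqref{eq:F2} is preserved by the dilation. So $f' \in \F(k-1,\Lambda')$ for a suitable $\Lambda'$.
\end{proof}

\section{Finiteness -- the proof of Theorem~\ref{thm:finite}}
\label{sec:finite}

We use the following case of Breuning's compactness theorem.

\begin{prop}[{\cite[Theorem~1.1]{Bre}}]
  \label{prop:breuning}
  Let $f_i : M_i \to \R^n$ be immersions of closed connected $m$-manifolds with $0 \in f_i(M_i)$ and with uniformly bounded volume and second fundamental form. Then along a subsequence there are diffeomorphisms $\varphi_i : M \to M_i$ such that $f_i \circ \varphi_i$ converge in $C^1$ to an immersion.
\end{prop}

The limit of embeddings need not be an embedding. In codimension one this does no harm, because the sheets can be ordered in only finitely many ways.

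\begin{lem}
  \label{lem:order}
  Let $f_i : M \to \R^{m+1}$ be smooth embeddings which converge in $C^1$ to an immersion $f$. Then along a subsequence the images $f_i(M)$ are mutually ambient isotopic.
\end{lem}

\begin{proof}
  Transverse intersections persist, so all branches of $f$ through a point have the same tangent space. The normal line is thus a continuous function on the compact set $f(M)$. Approximate it by a smooth line field near $f(M)$ which is transverse to $f$. Since $f_i(M)$ is two-sided, the field can be oriented along $f$. Let $\Psi(x,s)$ be the point at signed distance $s$ from $f(x)$ on the integral curve through $f(x)$.

  For small $\delta$, the map $\Psi$ is a $C^1$ local diffeomorphism on $M \times (-2\delta,2\delta)$, and it is injective on $U \times (-2\delta,2\delta)$ for all sufficiently small balls $U \subseteq M$. For large $i$ the hypersurface $f_i(M)$ is parametrized injectively by $x \mapsto \Psi(x,u_i(x))$, where $u_i \to 0$ in $C^1$. Set
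  \[
    Z = \{ (x,x',s) : x \ne x' ,\ |s| < \delta ,\ \Psi(x,s) = f(x') \} \,.
  \]
  The projection of $Z$ to the variable $x'$ is a local homeomorphism, so $Z$ is locally connected. The points $x$ and $x'$ stay a definite distance apart, so $Z_0 = Z \cap \{|s| \le \delta/2\}$ is compact. Hence $Z_0$ meets only finitely many components of $Z$. There is a locally constant sign $\epsilon$ on $Z$ with $\Psi(x',s') = \Psi(x,s+\epsilon s')$.

  If $|u| < \delta/4$, the map $x \mapsto \Psi(x,u(x))$ is injective exactly when the function
  \[
    g_u(x,x',s) = s + \epsilon\, u(x') - u(x)
  \]
  has no zero on $Z$, and zeros can occur only in $Z_0$. So $g_{u_i}$ has a constant sign on each component of $Z$. Pass to a subsequence for which these signs are independent of $i$ on the components meeting $Z_0$. Since $g_u$ is affine in $u$, the segment from $u_i$ to $u_j$ then gives a path of $C^1$ embeddings. Embeddings form a $C^1$-open set, so this path can be approximated by a smooth isotopy from $f_i(M)$ to $f_j(M)$. The isotopy extension theorem completes the proof.
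\end{proof}

The next lemma removes the dependence on $n$.

\begin{lem}
  \label{lem:project}
  For every immersion $f : M \to \R^n$ there is an immersion $g : M \to \R^{4m}$ with $\E(g) \le C(m)\,\E(f)$.
\end{lem}

\begin{proof}
  Let $G$ be a $4m \times n$ matrix with independent standard Gaussian entries. Almost surely $g = G \circ f$ is an immersion, since the unit tangent bundle of $M$ has dimension less than $4m$. Let $s_- \le s_+$ be the extreme singular values of $G$ on the tangent space at $x$. Then $|A_g| \le s_-^{-2}|GA|$ and the volume element is multiplied by at most $s_+^m$. The restrictions of $G$ to the tangent and normal spaces are independent, and $\mathbb{E}|GA|^m \le C(m)|A|^m$. The former restriction is a Gaussian $4m \times m$ matrix, so $s_-^{-q}$ is integrable for $q < 3m+1$ and $s_+$ has all moments. Hence $\mathbb{E}\,\E(g) \le C(m)\,\E(f)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
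  Suppose that (a) fails for a sequence of mutually non-diffeomorphic manifolds. By Lemmas~\ref{lem:area} and~\ref{lem:project} they immerse in $\R^{4m}$ with $\W \le C(m)(1+E)$. By Theorem~\ref{thm:normal} they immerse with bounded curvature and volume. This contradicts Proposition~\ref{prop:breuning}.

  Suppose that (b) fails for a sequence of mutually non-isotopic hypersurfaces. By Theorem~\ref{thm:normal} and the isotopy extension theorem we may assume that they have bounded curvature and volume and contain the origin. Proposition~\ref{prop:breuning} and Lemma~\ref{lem:order} give a contradiction.
\end{proof}

\begin{ex}
  \label{ex:sub}
  Let $p<m$. A handle of size $s$ attached to a round sphere adds $O(s^{m-p})$ to $\int|A|^p$ and $O(s^m)$ to the volume. So bounds on these two quantities allow arbitrarily many handles.
\end{ex}

\begin{ex}
  \label{ex:codim}
  For odd $q \ge 3$ the curves $t \mapsto ((1+q^{-2}\cos qt)e^{2it}, q^{-2}\sin qt)$ in $\mathbb{C} \times \R$ are $(2,q)$ torus knots with uniformly bounded length and curvature. Translate them into a half-space of $\R^3$ and rotate them about its boundary in $\R^{m+2}$. We get embeddings of $\Sphere^1 \times \Sphere^{m-1}$ with bounded volume and curvature. Their complements have the mutually non-isomorphic groups of these knots.
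\end{ex}

\section{Willmore energy and hyperbolic volume}
\label{sec:volume}

Here we prove Theorem~\ref{thm:volume}. We triangulate the knot exterior by Whitney cubes and label each vertex by a nearby cusp. Only tetrahedra with four different labels carry hyperbolic volume, and we show that their number is controlled by the size of the exceptional set $P$.

Let $\Sigma \subseteq \R^3$ be a torus whose bounded side $X$ is diffeomorphic to the exterior of a hyperbolic knot $K$. Let $\tilde X$ be the universal cover. We call the components of $\partial\tilde X$ \emph{cusps} and identify them with the parabolic fixed points in $\partial\mathbb{H}^3$. Write $v_3$ for the maximal volume of an ideal tetrahedron.

\subsection{Labelled triangulations}

The following is a form of Thurston's straightening argument~\cite[Chapter~6]{Thu}.

\begin{lem}
  \label{lem:labels}
  Consider a locally finite triangulation of the interior of $X$. Label the vertices of its lift equivariantly by cusps, so that over some collar of $\partial X$ each vertex is labelled by the adjacent cusp. If $N$ tetrahedra of $X$ have four different labels, then $\Vol(\Sphere^3 \setminus K) \le v_3 N$.
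\end{lem}

\begin{proof}
  Let $Y$ be the collar. Extend the labelling to an equivariant function $\ell$ on $\tilde X$, not necessarily continuous, which equals the adjacent cusp over $Y$. To a singular $3$-simplex assign the signed volume $\vol(\ell_0,\ldots,\ell_3)$ of the ideal tetrahedron spanned by the labels of its lifted vertices. This is a cocycle of the pair $(X,Y)$. The cocycles of two such functions $\ell$ and $\ell'$ differ by the coboundary of $\pm\sum_i (-1)^i \vol(\ell_0,\ldots,\ell_i,\ell_i',\ldots,\ell_2')$, which vanishes on $Y$. So the value on the fundamental class does not depend on $\ell$.

  Take an ideal triangulation of $X$ and label each point by a vertex of the smallest ideal simplex containing it. By Sperner's lemma the value is the sum of the signed volumes of the straightened tetrahedra. This sum is $\pm\Vol(\Sphere^3 \setminus K)$; see~\cite{Thu,Fra}. On the other hand, the tetrahedra of the given triangulation which are not contained in $Y$ form a relative fundamental cycle, and those with a repeated label contribute zero.
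\end{proof}

For an interior point $y$ of $X$ let $\delta(y) = \dist(y,\Sigma)$. Choose a shortest segment from $y$ to $\Sigma$, measurably in $y$. For a lift $\tilde y$ let $\xi(\tilde y)$ be the cusp at which the lifted segment ends. The ball $\Ball(y,\delta(y))$ lifts isometrically to a ball about $\tilde y$.

\begin{lem}
  \label{lem:two}
  There is an absolute constant $\eta \in (0,1)$ with the following property. Assume that $|A| \le \eta/\dist(\cdot,P)$ on $\Sigma$. Let $\delta = \delta(y)$ and assume that $P \cap \Ball(y,\delta/\eta)$ is empty or has diameter at most $\eta\delta$. Then $\xi$ takes at most two values on $\Ball(\tilde y,\delta/2)$ outside a set of volume $\delta^3/100$.
\end{lem}

\begin{proof}
  Take counterexamples $\Sigma_i$ with $\eta_i \to 0$, $y=0$ and $\delta=1$. Along a subsequence, the curvature of $\Sigma_i$ tends to zero locally uniformly off one point $p$, and $\Sigma_i$ converge locally in the Hausdorff sense to a closed set $F$ with $\dist(0,F)=1$.

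  Suppose that points of $\Sigma_i$ converge to a point other than $p$ and that their tangent planes converge to $L$. By continuation along the connected set $L \setminus \{p\}$, every point of this set is a $C^1$ limit of pieces of $\Sigma_i$. So $L \subseteq F$. Two such planes cannot cross, because $\Sigma_i$ is embedded. After passing to a further subsequence we may assume that all of them are horizontal. The point $p$ is not an isolated point of $F$, since $\Sigma_i$ is connected and encloses the unit ball. Hence $F$ is a union of horizontal planes, and the tangent planes of $\Sigma_i$ become horizontal locally uniformly off $p$.

  Let $L_+$ and $L_-$ be the planes of $F$ closest to $0$ from above and from below; one of them may be absent. Let $D$ be the closed horizontal disc of radius $\frac34$ about $0$, with an open disc of radius $\frac1{100}$ about the projection of $p$ removed. For large $i$, every upward ray from $D$ first meets $\Sigma_i$ near $L_+$, and does so transversally. The first point of intersection depends continuously on the starting point. Since $D$ is connected, all the lifted rays end on the same cusp $\xi_i^+$. We define $\xi_i^-$ in the same way.

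  Let $z \in \Ball(0,\frac12)$ project to the interior of $D$ and be strictly closer to $L_+$ than to $L_-$. The shortest segments from $z$ to $\Sigma_i$ converge to the vertical one. For large $i$ they lie in the region swept out by the rays, and end where one of the upward rays ends. So $\xi(\tilde z) = \xi_i^+$ for large $i$, and similarly for $L_-$. The remaining points $z$ have volume at most $\pi \cdot 10^{-4}$. By dominated convergence we get a contradiction.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:volume}}

\begin{proof}[Proof of the lower bound]
  Let $\Sigma$ be a torus of type $K$. By M\"obius invariance we may assume that its bounded side is the knot exterior. Recall that $\W = 2W$ and $W \ge 4\pi$. Apply Proposition~\ref{prop:smooth} with $\eta$ from Lemma~\ref{lem:two}. We obtain an isotopic torus, again denoted by $\Sigma$, and a set $P$ with $\#P \le CW$, where $W$ is the energy of the original torus.

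  Decompose the interior of $X$ into the maximal dyadic cubes $Q$ with $\diam Q \le \dist(Q,\Sigma)/100$. Adjacent cubes have comparable sizes, so they can be subdivided into a triangulation with at most $C$ tetrahedra in each cube. Label each lifted vertex $\tilde v$, equivariantly, by a value which $\xi$ takes on a subset of $\Ball(\tilde v,\delta(v)/4)$ of largest volume. Near $\partial X$ this is the adjacent cusp.

  Call $Q$ \emph{good} if its centre $y$ satisfies the hypothesis of Lemma~\ref{lem:two}, and \emph{bad} otherwise. For a vertex $v \in Q$, the ball $\Ball(v,\delta(v)/4)$ lies in $\Ball(y,\delta(y)/2)$ and has volume larger than $0.06\,\delta(y)^3$. So the vertices of a good cube carry at most two labels. By Lemma~\ref{lem:labels} it remains to show that there are at most $C\,\#P$ bad cubes.

  Let $P_j = P$ for very negative $j$, and let $P_{j+1}$ be a maximal $2^{j+1}$-separated subset of $P_j$. Then every point of $P$ is within $2^{j+1}$ of $P_j$. Let $Q$ be bad, with centre $y$ and $\delta = \delta(y)$. Choose $j$ with $2^{j+1} \le \eta\delta/4 < 2^{j+2}$. Then $P_j$ has two distinct points in $\Ball(y,2\delta/\eta)$. They cannot both belong to $P_{j'}$ when $2^{j'} > 4\delta/\eta$. So this ball contains a point $p \in P_i \setminus P_{i+1}$ for some $i$ with $\eta\delta/16 \le 2^i \le 4\delta/\eta$. We charge $Q$ to $p$. Each $p$ determines $i$, and the cubes charged to it are disjoint, have size comparable to $2^i$ and lie within distance $C2^i$ of $p$. So there are at most $C$ of them.
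\end{proof}

\begin{proof}[Proof of the upper bound and of optimality]
  Ram\'irez Alfons\'in and Rasskin~\cite{RR} showed that a nontrivial knot $K$ is represented by a necklace of at most $5\cross(K)$ round balls. The balls have disjoint interiors, consecutive balls are tangent, and the polygon through their centres has type $K$. Shrink all balls slightly about their centres. At the scale of the gap, two consecutive spheres are then smoothly close to a pair of parallel planes. We join them by a copy of one fixed smooth neck, which costs a bounded amount of energy by scale invariance. The result is a torus of type $K$ with $W \le C\cross(K)$.

  The two-bridge knot $(2,\ldots,2)$ of length $2k$ is hyperbolic. It has a prime alternating diagram with $4k$ crossings and twist number $2k$. Lackenby~\cite{Lac} proved that such a diagram with twist number $t$ forces the volume to be at least $v_3(t-2)/2$. So the volume is at least $v_3(k-1)$, and all three quantities in Theorem~\ref{thm:volume} are comparable to $k$.
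\end{proof}

\end{document}
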